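\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[boxed,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\est}{\mathrm{est}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Up}{\mathrm{Up}}
\newcommand{\Down}{\mathrm{Down}}

\title{An $n^{o(1)}$ Time Algorithm for Incremental and Offline Approximate Distances in Directed Planar and Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A {\em dynamic distance oracle} maintains a changing weighted graph and reports the distance from one given vertex to another. We show that $(1+\epsilon)$-approximate distances in directed planar graphs can be maintained in $n^{o(1)}$ time per operation under insertions, and under deletions whose times are known in advance. Here $\epsilon>0$ is fixed and the weights are polynomially bounded. The best earlier bound was $\tilde O(\sqrt n)$ \cite{DPW22}.

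For arbitrary online updates we obtain $n^{1/2+o(1)}$ update time and $n^{o(1)}$ query time, in place of $\tilde O(n^{2/3})$ for both. The results extend to directed graphs that exclude any fixed minor.
\end{abstract}

\section{Introduction}

In the dynamic distance problem a weighted graph undergoes edge insertions and deletions, and between these updates we are asked for the distance from one vertex to another. The problem is {\em incremental} if there are only insertions, and {\em offline} if the whole sequence of updates is given at the start. For planar graphs, a recurring question is whether the time per operation can be brought below $\sqrt n$, the size of a balanced separator.

Exact distances in directed planar graphs can be maintained in $\tilde O(n^{2/3})$ time per operation \cite{FR06,Kle05}. Das, Probst Gutenberg and Wulff-Nilsen achieved $\tilde O(\sqrt n)$ for offline weight updates and for online weight decreases \cite{DPW22}. Abboud and Dahlgaard showed that an exponent below $1/2$, even offline, gives a truly subcubic algorithm for all-pairs shortest paths \cite{AD16}. (A refutation of the corresponding hardness conjecture has recently been announced; see \cite{KW26}.)

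For $(1+\epsilon)$-approximate distances in {\em undirected} planar graphs the barrier has been removed. After bounds of $\tilde O(n^{2/3})$ \cite{KS98} and $\tilde O(\sqrt n)$ \cite{ACG12}, Chang, Krauthgamer and Tan obtained polylogarithmic time offline \cite{CKT22}, and Filtser, Goranci, Patel and Probst Gutenberg obtained $n^{o(1)}$ time online \cite{FGPP24}. These two algorithms repeatedly replace a part of the graph by a small planar graph with nearly the same distances between its terminals.

Directed graphs admit no such replacement. Karczmarz and W{\l}odarczyk proved that a planar graph may need $\Omega(k^2)$ vertices merely to preserve reachability among $k$ terminals \cite{KW26}. For reachability they gave bounds of $O(n^{0.49})$ offline and $O(n^{0.664})$ online, and they asked for which dynamic planar problems $\sqrt n$ is a true barrier. Approximate distances in directed planar graphs have a static oracle due to Thorup \cite{Tho04} and a deletions-only oracle with $\tilde O(\sqrt n)$ time per operation due to Karczmarz \cite{Kar18}. Once insertions are allowed, we know of no published bound better than those for exact distances.

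\subsection*{Our Contribution}
We show that $\sqrt n$ is not a barrier for directed approximate distances in the incremental and offline settings. Fix $r\ge4$. Let the graph have $n$ vertices and weights in $\{1,\dots,W\}$, and let it be $K_r$-minor-free at all times. Planar graphs are covered by $r=5$, and no embedding is needed. For $0<\epsilon\le 1/2$ put
\[
Z=\lceil \epsilon^{-1}\log (nW)\rceil .
\]
We say that deletions are {\em announced} if every edge comes with the index of the update that will delete it, or with $\infty$. This includes both the incremental and the offline setting.

\begin{theorem}\label{thm:announced}
For every integer $1\le d\le\log n$, there is a $(1+\epsilon)$-approximate distance oracle for directed $K_r$-minor-free graphs that supports insertions and announced deletions in $n^{1/d}Z^{O(d)}$ amortized expected time, and queries in $Z^{O(d)}$ time.
\end{theorem}

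\begin{theorem}\label{thm:online}
For every integer $1\le d\le\log n$, there is such an oracle that supports arbitrary online insertions and deletions in $n^{1/2+4/d}Z^{O(d)}$ amortized expected time, and queries in $Z^{O(d)}$ time.
\end{theorem}

Both oracles take $nZ^{O(d)}$ expected time to initialize. Their answers are always correct, and the time bounds hold against an adaptive adversary. For $W=n^{O(1)}$ and $1/\epsilon=(\log n)^{O(1)}$, Theorem \ref{thm:announced} gives $2^{O(\sqrt{\log n\log\log n})}$ time per operation. Alternatively, it gives $O(n^\delta)$ update time with polylogarithmic query time for any constant $\delta>0$. We do not obtain a subpolynomial bound for unannounced deletions.

Our method has parallels with the space-efficient reachability algorithm of Chakraborty and Tewari for layered planar graphs \cite{CT15}. They work in an auxiliary graph whose edges stand for paths, and they examine it only through queries to a shallow recursion. Since two crossing paths can exchange their ends, they need to remember only one extreme vertex on each gridline. We also keep extreme vertices on lines, but a changing graph offers no gridlines. We use short walks of the graph itself as lines and choose them at random. The exchange of ends lets us reroute any walk that meets a line through that line, by a binary search with approximate distance queries. The excluded minor forces two random routes to meet with constant probability, so a few lines suffice to break up the auxiliary graph, although that graph need not be minor-free.

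Several ingredients are borrowed. First and last connections to a directed path, scale by scale, are central to Thorup's oracle \cite{Tho04}, and path separators for minor-free graphs are due to Abraham and Gavoille \cite{AG06}. Hub labels come from \cite{CHKZ03}, and building each distance scale from the previous one is familiar from hopsets \cite{Coh00}. Lemma \ref{lem:meet} is the random embedding argument of Biswal, Lee and Rao \cite{BLR10}, in the form used by Korhonen and Lokshtanov \cite{KL24}. We combine it with a halving argument in the spirit of \cite{Lit88} and with random ball growing \cite{LS93,Bar96}. The recursion on time is standard \cite{Epp94,CGHPS20}.

Section \ref{sec:prelim} fixes the notation and defines the labelings that we maintain. Section \ref{sec:main} shows how to glue labelings and derives both theorems.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, $[\ell]=\{1,\dots,\ell\}$, and $n\ge2$. We use a RAM with words of $\Theta(\log(nW))$ bits. Hidden constants, including the degrees of polynomials written $\poly(\cdot)$, depend only on $r$. The length $|\omega|$ of a walk $\omega$ is its total weight. A {\em trivial} walk consists of one vertex.

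A directed graph is $K_r$-minor-free if its underlying undirected graph is. The input has at most one edge for each ordered pair of vertices, so a subgraph with $N$ vertices has $O(N)$ edges \cite{Mad67}. The following result is needed only for Theorem \ref{thm:online}.

\begin{proposition}[\cite{BKLLM25}]\label{prop:sep}
In a $K_r$-minor-free graph with $N$ vertices one can find, in $O(N)$ time, a set of $O(\sqrt N)$ vertices whose removal leaves components with at most $2N/3$ vertices each.
\end{proposition}

\subsection{Labelings and their properties}

We never write a walk out. A {\em stored walk} is a record that describes a vertex, an edge, the concatenation of two stored walks, or the part of a stored walk between two positions. It holds the two ends, the number of positions and the length of its walk. A record of the last kind also holds the length of the omitted prefix. The {\em depth} of a stored walk is the number of records on a longest chain of pointers from it. By following one such chain we can find the vertex at a given position, and the length of the prefix ending there, in time proportional to the depth.

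\begin{definition}[Labeling]
A \emph{labeling} of $G$ gives each vertex $v$ a set $\Out(v)$ of stored walks of $G$ that start at $v$, and a set $\In(v)$ of stored walks of $G$ that end at $v$. Both sets contain the trivial walk. Put
\[
\est(u,v)=\min\{|\omega|+|\omega'| : \omega\in\Out(u),\ \omega'\in\In(v),\ \omega \text{ ends where } \omega' \text{ starts}\}.
\]
The labeling has \emph{stretch} $\alpha$ if $\est(u,v)\le\alpha\,\dist_G(u,v)$ for all $u,v$. It has \emph{cost} $\tau$ if the two sets of any vertex have size at most $\tau$, can be produced in time $\tau$, and contain only walks of depth at most $\tau$.
\end{definition}

Always $\est(u,v)\ge\dist_G(u,v)$. The estimate, together with a stored walk of that length, is found in $\poly(\tau)$ time. A single edge or vertex has a labeling of stretch $1$ and constant cost.

We also use a standard fact about intervals. For $i\in[\ell]$ let
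\[
\Up(i)=\{2^s\lceil i/2^s\rceil : 0\le s\le\log\ell\}\cap[\ell],\qquad
\Down(i)=\{2^s\lfloor i/2^s\rfloor : 0\le s\le\log\ell\}\cap[\ell].
\]

\begin{claim}\label{clm:dyadic}
If $1\le i\le i'\le\ell$, then $\Up(i)$ and $\Down(i')$ have a common element.
\end{claim}
\begin{proof}
Take the largest $s$ for which $[i,i']$ contains a multiple of $2^s$. This multiple is unique, because one of any two consecutive multiples is divisible by $2^{s+1}$. It therefore lies in both sets.
\end{proof}

\section{Approximate Distances in Minor-Free Graphs}\label{sec:main}

Both oracles rest on the following theorem. It glues labelings in time that depends on the size of the boundary and not on the size of the pieces.

\begin{theorem}\label{thm:glue}
Let a $K_r$-minor-free graph $G$ be the union of subgraphs $G_1,\dots,G_m$, called \emph{pieces}. Let $Y\subseteq V(G)$ contain every vertex that lies in more than one piece, and put $k=\sum_i|Y\cap V(G_i)|$. Suppose we are given the sets $Y\cap V(G_i)$, a way to find the piece of any other vertex in $O(\log n)$ time, and a labeling of each piece with stretch $\alpha\le2$ and cost $\tau$. Then in expected time $(k+1)\,\poly(\tau,Z)$ we can compute a labeling of $G$ with stretch $(1+\frac1{8Z})\alpha$ and cost $\tau\,\poly(Z)$.
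\end{theorem}

The new labeling refers to the old ones and leaves them intact. Section \ref{sec:H} reduces Theorem \ref{thm:glue} to a problem about an auxiliary graph, and Section \ref{sec:algo} solves that problem. Section \ref{sec:dyn} gives the two applications.

\subsection{The Auxiliary Graph $H$}\label{sec:H}

For $v\notin Y$, let $\Out_0(v)$ and $\In_0(v)$ be the sets of $v$ in the labeling of its piece. For $v\in Y$, let them contain only the trivial walk.

Take all walks in the two sets of $v$ in the labeling of $G_i$, for all $i$ and all $v\in Y\cap V(G_i)$. Regard each of them as an edge from its first vertex to its last, weighted by its length. These $O(k\tau)$ edges form the {\em skeleton} $S$. Its vertex set $P$ contains $Y$.

\begin{lemma}\label{lem:skeleton}
Suppose $v$ is reachable from $u$ in $G$. Then there are $\omega\in\Out_0(u)$, ending at some $p$, and $\omega'\in\In_0(v)$, starting at some $q$, such that either $p=q$ or $p,q\in P$, and
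\[
|\omega|+\dist_S(p,q)+|\omega'|\le\alpha\,\dist_G(u,v).
\]
Here $\dist_S(p,p)=0$ for every vertex $p$.
\end{lemma}
\begin{proof}
Take a shortest path from $u$ to $v$. If it avoids $Y$, it lies in one piece, and the labeling of that piece gives $\omega,\omega'$ with $p=q$.

Otherwise cut the path at its vertices in $Y$. Each part lies in one piece. Replace it by the two walks that give the estimate for its ends in that piece. The total length grows by a factor of at most $\alpha$. All these walks are edges of $S$, except for the first one if $u\notin Y$ and the last one if $v\notin Y$. Take the exceptions as $\omega$ and $\omega'$, and use a trivial walk at an end that lies in $Y$.
\end{proof}

A {\em table} $T$ gives sets $\Out_T(p)$ and $\In_T(p)$ of walks of $G$, as in a labeling, but only to the vertices $p\in P$. It is stored explicitly, and its {\em width} is the largest size of a set. A table extends to a labeling $\Lambda(T)$ of $G$ by
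\[
\Out(v)=\Out_0(v)\cup\{\omega\omega' : \omega\in\Out_0(v)\text{ ends at some }p\in P,\ \omega'\in\Out_T(p)\},
\]
and symmetrically for $\In(v)$. These sets are produced on demand.

Put $J=\lceil\log(2nW)\rceil$ and $\gamma=1/(16ZJ)$, so that $(1+\gamma)^J\le1+\frac1{8Z}$. We build tables $T_0,\dots,T_J$ that satisfy
\begin{equation}\label{eq:table}
\est_{T_j}(p,q)\le(1+\gamma)^j\,\dist_S(p,q)\qquad\text{whenever }\dist_S(p,q)<2^j .
\end{equation}
By Lemma \ref{lem:skeleton} and $\alpha\le 2$, this implies
\begin{equation}\label{eq:oracle}
\est_{\Lambda(T_j)}(u,v)\le\alpha(1+\gamma)^j\,\dist_G(u,v)\le4\,\dist_G(u,v)\qquad\text{whenever }\dist_G(u,v)<2^{j-1}.
\end{equation}
All finite distances are less than $nW\le2^{J-1}$, so $\Lambda(T_J)$ has the stretch required by Theorem \ref{thm:glue}.

Since weights are at least $1$, the table $T_0$ needs only trivial walks. Suppose now that $j<J$ and that $T_j$ has been built, with width $\poly(Z)$ and depth at most $\tau+\poly(Z)$. We confirm these two bounds at the end of Section \ref{sec:algo}. Put
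\[
D=2^j,\qquad \rho=18/\gamma,\qquad L=D/\rho,\qquad h=20\rho+11 .
\]

Consider the edges of $S$ and the walks of $T_j$ that have length at most $4D$. For each ordered pair of distinct vertices joined by one of them, keep a shortest one and call it a {\em link}. Cut each link into {\em segments} as follows: take its longest prefix of length at most $L$, skip the next edge, and repeat on the rest. Segments may be trivial, and they are found by binary search. A segment and the edge skipped after it have total length more than $L$. Hence a link has at most $4\rho+1$ segments.

The graph $H$ has {\em nodes} and {\em arcs}, and each node $x$ carries a walk $\sigma_x$ of $G$ with $|\sigma_x|\le L$.
\begin{itemize}
\item Each segment is a node. Each vertex that is an end of a link is also a node, and it carries the trivial walk.
\item Consecutive segments of a link are joined by an arc that carries the skipped edge.
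\item For a link from $p$ to $q$, an arc of length $0$ goes from the node $p$ to the first segment, and another goes from the last segment to the node $q$.
\end{itemize}
A directed walk $\Pi$ in $H$ thus spells a walk in $G$, whose length we denote by $|\Pi|$. Call $\Pi$ {\em short} if it joins two distinct nodes, has at most $h$ nodes counted with multiplicity, and has $|\Pi|\le4D$.

\begin{lemma}\label{lem:short}
If $p,q\in P$ and $D\le\dist_S(p,q)<2D$, then $H$ has a short walk $\Pi$ from $p$ to $q$ with $|\Pi|\le(1+\gamma)^j\dist_S(p,q)$.
\end{lemma}
\begin{proof}
On a shortest path from $p$ to $q$ in $S$, take the first edge at whose end the length reaches $D$. The parts before and after this edge are both shorter than $D$. By \eqref{eq:table}, each can be replaced by two walks of $T_j$. We get five walks of total length at most $(1+\gamma)^j\dist_S(p,q)\le4D$. Drop the closed ones and replace the others by the links with the same ends. The resulting walk in $H$ has at most $5(4\rho+1)+6=h$ nodes.
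\end{proof}

If there are no links, we may take $T_{j+1}=T_j$. Otherwise let $N_H\ge2$ be the number of nodes. Then $N_H\le k\tau\,\poly(Z)$, and $H$ has $O(N_H)$ arcs. There are at most $n^2$ links, so $\log N_H=O(Z)$.

\subsection{Description of the Algorithm}\label{sec:algo}

We give each node $x$ a set $\Out_H(x)$ of walks of $G$ that start where $\sigma_x$ starts, and a set $\In_H(x)$ of walks of $G$ that end where $\sigma_x$ ends. A short walk $\Pi$ from $x$ to $y$ is {\em served} if some walk in $\Out_H(x)$ ends where some walk in $\In_H(y)$ starts, and the two have total length at most $|\Pi|+18L$. Our goal is to serve all short walks with sets of size $\poly(Z)$.

We cannot afford to look for common vertices of two stored walks. The next lemma, which resembles the crossing lemma of \cite{CT15}, makes this unnecessary.

\begin{lemma}\label{lem:cross}
Let $e$ and $f$ be nodes, let $\sigma_e$ go from $p$ to $q$, and let $\sigma_f=v_1\cdots v_\ell$. There is a test, running in $\poly(\tau,Z)$ time, that either fails or returns an index $i(e)\in[\ell]$, a walk from $p$ to $v_{i(e)}$ and a walk from $v_{i(e)}$ to $q$, both of length at most $8L$. It does not fail if $\sigma_e$ and $\sigma_f$ share a vertex.
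\end{lemma}
\begin{proof}
We use the estimates of $\Lambda(T_j)$. Call an index $i$ {\em good} if $\est(p,v_i)\le8L$, and regard $0$ as not good. The test fails if $\ell$ is not good. Otherwise, binary search finds a good index $i$ such that $i-1$ is not good; this does not require monotonicity. The test succeeds with $i(e)=i$ if $\est(v_i,q)\le8L$, and fails otherwise.

Suppose $v_c$ lies on $\sigma_e$. For $i'\ge c$, following $\sigma_e$ and then $\sigma_f$ gives $\dist_G(p,v_{i'})\le2L<D/2$. By \eqref{eq:oracle}, every $i'\ge c$ is good, and so $i\le c$. Following $\sigma_f$ from $v_i$ to $v_c$ and then $\sigma_e$ gives $\dist_G(v_i,q)\le2L$. By \eqref{eq:oracle} again, the test succeeds.
\end{proof}

The algorithm maintains a set $X$ of nodes and works in the induced subgraph $H[X]$. Its basic step is ${\tt Pivot}(f)$, which uses $\sigma_f=v_1\cdots v_\ell$ as a line. The node $f$ need not belong to $X$. The step tests every $e\in X$ against $f$, and $M$ denotes the set of nodes that pass. It then adds walks to the sets $\Out_H$ and $\In_H$ as described next, and finally deletes $M$ from $X$.

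Put $\xi=L/h$ and $B=(4\rho+1)h$. Give an arc $a=(x,y)$ the {\em forward price} $1+\lfloor(|\sigma_x|+|a|)/\xi\rfloor$ and the {\em backward price} $1+\lfloor(|a|+|\sigma_y|)/\xi\rfloor$.

For each $x\in X$ and each integer $0\le t\le B$, consider the nodes of $M$ that $x$ reaches in $H[X]$ by a walk of forward price at most $t$. If there are any, let ${\rm first}(x,t)$ be one with the smallest index $i(\cdot)$. Prices are positive, so these nodes are computed in order of increasing $t$ by scanning the arcs. If $e={\rm first}(x,t)$, the same computation gives a stored walk of length at most $t\xi$ from the start of $\sigma_x$ to the start of $\sigma_e$. Extend this walk to $v_{i(e)}$ by Lemma \ref{lem:cross}. For every $c\in\Up(i(e))$, extend it further along $\sigma_f$ to $v_c$, and add the result to $\Out_H(x)$.

Symmetrically, let $e={\rm last}(y,t)$ have the largest index among the nodes of $M$ that reach $y$ in $H[X]$ at backward price at most $t$. For every $c\in\Down(i(e))$, add to $\In_H(y)$ the walk that runs from $v_c$ along $\sigma_f$ to $v_{i(e)}$, then to the end of $\sigma_e$, and then to the end of $\sigma_y$.

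Since $\ell\le L+1$, one pivot adds $O(BJ)$ walks to each set.

\begin{lemma}\label{lem:pivot}
${\tt Pivot}(f)$ serves every short walk of $H[X]$ that contains a node of $M$.
\end{lemma}
\begin{proof}
Let $\Pi$ be such a walk from $x$ to $y$, passing through $z\in M$. Let $t$ be the forward price of its part up to $z$, and $t'$ the backward price of its part from $z$ on. As $\Pi$ has fewer than $h$ arcs, $(t+t')\xi\le|\Pi|+h\xi=|\Pi|+L$. In particular $t,t'\le B$.

The nodes $e={\rm first}(x,t)$ and $e'={\rm last}(y,t')$ exist and satisfy $i(e)\le i(z)\le i(e')$. By Claim \ref{clm:dyadic} there is some $c\in\Up(i(e))\cap\Down(i(e'))$. The two corresponding walks through $v_c$ have total length at most $(t+t')\xi+8L+8L+|\sigma_f|\le|\Pi|+18L$.
\end{proof}

It remains to choose the pivots. Put
\[
g=\lceil\log N_H\rceil,\qquad \theta=\frac1{12hg},\qquad
\Delta=2\Big\lceil\frac{\ln(N_H/\theta)}{\theta}\Big\rceil,\qquad
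R=\Big\lceil\frac{128r^4\Delta\ln(N_H+1)}{\theta}\Big\rceil .
\]
All of $g,1/\theta,\Delta,R$ are at most $\poly(Z)$. A {\em route} is a walk with at most $\Delta$ edges in the underlying simple undirected graph of $H[X]$. A single node of $X$ is a route. The {\em trace} of a route is the set of all vertices on the walks $\sigma_x$ of its nodes. It induces a connected subgraph of the underlying graph of $G$. Algorithm \ref{algo:split} pivots on random routes and then divides what is left.

\begin{algorithm}[ht]
\KwIn{A set $X$ of nodes of $H$}
$X_0\leftarrow X$ and $N\leftarrow|X|$\;
\lIf{$N=1$}{\Return}
\For{$R$ rounds}{
  choose $s,s'\in X_0$ uniformly and independently\;
  \If{$H[X]$ has a route from $s$ to $s'$}{
    choose one such route uniformly\;
    run ${\tt Pivot}(f)$ for each of its nodes $f$\;
  }
}
\While{some node of $X$ is not in a ball}{
  start a new ball at this node\;
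  grow it in steps, each adding all its neighbors in $X$ (in either direction) that are in no ball; before each step stop with probability $\theta$, and stop if there are no such neighbors\;
}
call ${\tt Split}$ on every ball with at most $N/2$ nodes\;
\caption{${\tt Split}(X)$}\label{algo:split}
\end{algorithm}

The next lemma is the only place in the proof of Theorem \ref{thm:glue} where the excluded minor is used.

\begin{lemma}\label{lem:meet}
Let $C\subseteq X$ be a nonempty set in which every two nodes are joined by a route. \emph{Draw} a route by choosing its two ends uniformly and independently from $C$, and then a uniform route between them. The traces of two independent draws intersect with probability at least $1/(2r^4)$.
\end{lemma}
\begin{proof}
Subdivide every edge of $K_r$ twice. The resulting pattern has vertices $a_i$ and $b_{ij}$, and edges $a_ib_{ij}$ and $b_{ij}b_{ji}$, for distinct $i,j\in[r]$. Orient its edges arbitrarily. Map its vertices to independent uniform nodes of $C$, and its edges to independent uniform routes between the images of their ends. Two edges without a common end then receive two independent draws. There are at most $2r^4$ such pairs of edges. By the union bound, it suffices to show that the traces of some such pair always intersect.

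Suppose they do not. Let $A_i$ be the union of the traces of the edges $a_ib_{ij}$, over all $j\neq i$. The sets $A_i$ are connected and pairwise disjoint. The trace of $b_{ij}b_{ji}$ meets $A_i$ and $A_j$. It avoids all the other sets $A_l$ and the traces of all the other middle edges. Hence it contains a path from $A_i$ to $A_j$ whose interior avoids every $A_l$, and these paths are pairwise disjoint. This is a $K_r$ minor of $G$, a contradiction.
\end{proof}

During a call of ${\tt Split}$, say that $X$ is {\em crowded} if it has a subset $C$ of more than $N/2$ nodes, every two of which are joined by a route in $H[X]$.

\begin{lemma}\label{lem:crowded}
After the $R$ rounds, $X$ is crowded with probability at most $\theta$.
\end{lemma}
\begin{proof}
Let $\nu(x,y)$ be the current number of routes from $x$ to $y$, and put
\[
\Phi=\sum_{x,y\in X_0}\ln(1+\nu(x,y)).
\]
The value $\Phi$ is nonnegative and never increases. Since $\nu(x,y)\le(N+1)^\Delta$, initially $\Phi\le2N^2\Delta\ln(N+1)$.

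Suppose $X$ is crowded at the start of a round, and fix a set $C$ that shows this. With probability at least $1/4$ we have $s,s'\in C$. Given this event, the chosen route is a draw in the sense of Lemma \ref{lem:meet}. By Lemma \ref{lem:cross}, the round deletes every node whose walk meets the trace of this route. It therefore destroys every route whose trace meets that trace.

For $x,y\in C$, let $\kappa(x,y)$ be the fraction of the routes from $x$ to $y$ that are destroyed. By Lemma \ref{lem:meet}, the average of $\kappa$ over $C\times C$ has conditional expectation at least $1/(2r^4)$. As $\nu\ge1$ for these pairs, the term of $(x,y)$ in $\Phi$ drops by
\[
-\ln\Big(1-\frac{\kappa\nu}{1+\nu}\Big)\ge\frac\kappa2 .
\]
So the expected drop of $\Phi$ in this round is at least $\frac14\cdot\frac{N^2}4\cdot\frac1{4r^4}=\frac{N^2}{64r^4}$.

If $X$ is crowded at the end, then it was crowded before every round, because nodes are only deleted. The probability $\pi$ of this event thus satisfies $R\pi N^2/(64r^4)\le2N^2\Delta\ln(N+1)$, which gives $\pi\le\theta$.
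\end{proof}

An arc is {\em lost} in a call if both its ends survive the $R$ rounds but are not passed to the same recursive call. A {\em run} is an execution of ${\tt Split}$ on the set of all nodes of $H$.

\begin{lemma}\label{lem:lost}
In one run, each arc is lost with probability at most $1/(4h)$. Every short walk that has no lost arc is served.
\end{lemma}
\begin{proof}
Fix a call and an arc whose ends survive its rounds. Consider the first moment at which a ball contains an end of the arc. Unless this ball stops growing at once, it will contain the other end too. So the ends are separated with probability at most $\theta$.

Otherwise the arc can be lost only if some ball has more than $N/2$ nodes. Then either $X$ is crowded, or this ball grew for more than $\Delta/2$ steps. The first event has probability at most $\theta$ by Lemma \ref{lem:crowded}. The second has probability at most $N(1-\theta)^{\Delta/2}\le\theta$. Thus an arc that enters a call is lost in it with probability at most $3\theta$. An arc enters at most $g$ calls, since the sizes halve, and $3\theta g=1/(4h)$.

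Now take a short walk with no lost arc. As long as none of its nodes is deleted, the whole walk passes from each call to one recursive call. This cannot go on forever, because the walk has two distinct nodes. The first pivot that deletes one of its nodes serves it, by Lemma \ref{lem:pivot}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glue}]
Let $m_H$ be the number of arcs of $H$. Make $Q=h\lceil3\ln(2m_H)\rceil$ independent runs, and check that every arc is lost in fewer than $Q/h$ of them. By Lemma \ref{lem:lost} and the Chernoff bound, a given arc violates this with probability at most $(e/4)^{Q/h}\le1/(2m_H)$. So the check succeeds with probability at least $1/2$. If it fails, discard the runs and start again.

A short walk has fewer than $h$ arcs. Once the check succeeds, each short walk therefore has a run in which none of its arcs is lost, and that run serves it. Obtain $T_{j+1}$ from $T_j$ by adding, for every $p\in P$ that is a node, the sets $\Out_H(p)$ and $\In_H(p)$ from all $Q$ runs. If $D\le\dist_S(p,q)<2D$, then Lemma \ref{lem:short} gives
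\[
\est_{T_{j+1}}(p,q)\le(1+\gamma)^j\dist_S(p,q)+18L\le(1+\gamma)^{j+1}\dist_S(p,q),
\]
because $18L=\gamma D$. Closer pairs are already handled by $T_j$. This proves \eqref{eq:table} for $j+1$.

A node takes part in at most $QgR(\Delta+1)$ pivots, so one scale adds $\poly(Z)$ to the width. This amount depends neither on $\tau$ nor on the width of $T_j$. Each new walk has length $O(D)$ and is a concatenation of $O(B)$ parts. Each part is an edge, a part of a link, or a walk from $\Lambda(T_j)$. Hence the depth of $T_{j+1}$ exceeds the larger of $\tau$ and the depth of $T_j$ by $O(B)$. Summing over the $J$ scales, all tables have width $\poly(Z)$ and depth at most $\tau+\poly(Z)$. Consequently $\Lambda(T_J)$ has cost $\tau\,\poly(Z)$.

Finally we bound the time. A pivot takes $\poly(\tau,Z)$ time per node and arc of $H[X]$. To choose a uniform route, count the walks to $s'$ of each number of edges up to $\Delta$ from every node. Then choose the number of edges and the successive nodes in proportion to these counts. This takes $\Delta$ passes over $H[X]$, with integers of $O(\Delta\log N_H)$ bits. Growing the balls takes linear time, and the calls at one recursion depth have disjoint inputs. So each of the $J$ scales takes $(k+1)\,\poly(\tau,Z)$ expected time.
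\end{proof}

\subsection{The Dynamic Oracles}\label{sec:dyn}

In both oracles, every labeling is obtained from single edges and vertices by at most $d+2$ nested applications of Theorem \ref{thm:glue}. Since $d+2\le3\log n\le3\epsilon Z$, its stretch is at most
\[
\Big(1+\frac1{8Z}\Big)^{d+2}\le e^{3\epsilon/8}\le1+\epsilon .
\]
In particular, the hypothesis $\alpha\le2$ always holds. The cost after $i$ applications satisfies $\tau_0=O(1)$ and $\tau_{i+1}\le\tau_i\,\poly(Z)$. Hence all costs, and the query time, are $Z^{O(d)}$. A gluing with parameter $k$ takes $(k+1)Z^{O(d)}$ expected time on every input, so the updates may depend on earlier answers.

A subgraph with $N$ vertices can be labeled {\em from scratch} in $N\,\poly(Z)$ expected time, by gluing its single edges and vertices. Put $b=\lceil n^{1/d}\rceil$.

\begin{proof}[Proof of Theorem \ref{thm:announced}]
Let time $t\ge0$ be the moment after $t$ updates. For $0\le i\le d$, divide time into consecutive {\em blocks} of level $i$, each of length $b^{d-i}$. For a block $I$, let $G_I$ have all $n$ vertices and the edges that are present throughout $I$. A reinserted edge counts as a new edge. Because deletions are announced, $G_I$ is known when $I$ begins. It is a subgraph of the graph at that time, so it is $K_r$-minor-free.

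When a block $I$ begins, we compute a labeling of $G_I$, treating longer blocks first. At level $0$ we do so from scratch. This takes $\poly(Z)$ amortized time per update, as $b^d\ge n$.

At a level $i\ge1$, let $I'$ be the block of level $i-1$ that contains $I$. Then $G_I$ consists of $G_{I'}$ and a set $F$ of edges, each of which is inserted or deleted during $I'$. So $|F|\le|I'|=b|I|$. We list $F$ in $O(|I'|\log n)$ time from the record of insertions and a search tree of the announced deletion times. Now glue $G_{I'}$ and the single edges of $F$, taking as $Y$ the set of ends of these edges. Here $k\le4|F|$, so the expected time is $b|I|Z^{O(d)}$, which we charge to the preceding block of the same level. The blocks that begin at time $0$ take $nZ^{O(d)}$ expected time in total.

Over all levels, the amortized expected time is $n^{1/d}Z^{O(d)}$. A block of level $d$ is a single moment, so its labeling is a labeling of the current graph.
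\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:online}]
We build a tree of subgraphs whose root is the current graph. Let $c$ be a sufficiently large constant. A subgraph $U$ with $N\le cb^4$ vertices is a leaf.

Otherwise, apply Proposition \ref{prop:sep} in stages, in each stage to all components that still have more than $N/(4b)$ vertices. There are $O(\log b)$ stages, and each removes $O(\sqrt{bN})$ vertices. The set $Y$ of removed vertices thus has size $O(b\sqrt N)$, which is at most $N/(2b)$ by the choice of $c$. Collect the remaining components greedily into at most $4b+1$ groups with at most $N/(2b)$ vertices each. Each group defines a child of $U$, consisting of the group, the set $Y$, and the edges with an end in the group. Edges inside $Y$ go to the first child.

A child has at most $N/b$ vertices, so the tree has depth at most $d$. We label the leaves from scratch, and every other subgraph by gluing its children along $Y$. For this gluing $k=O(b^2\sqrt N)$, which is at most $N$ by the choice of $c$. The children of $U$ therefore have at most $2N$ vertices in total. The whole construction takes $nZ^{O(d)}$ expected time.

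Inserted edges are kept in a separate list $F$. To delete an edge that is not in $F$, remove it from its leaf and recompute the labelings of this leaf and its ancestors. After every update, glue the root and the single edges of $F$ to obtain a labeling of the current graph. When $|F|$ reaches $\sqrt n$, rebuild the tree and empty $F$. The amortized expected time per update is
\[
\Big(b^4+d\,b^2\sqrt n+\sqrt n+\frac n{\sqrt n}\Big)Z^{O(d)}\le n^{1/2+4/d}Z^{O(d)} .\qedhere
\]
\end{proof}

Finally, let $W=n^{O(1)}$ and $1/\epsilon=(\log n)^{O(1)}$, so that $Z=(\log n)^{O(1)}$, and choose $d=\lceil\sqrt{\log n/\log\log n}\,\rceil$. Then both $n^{1/d}$ and $Z^{O(d)}$ are $2^{O(\sqrt{\log n\log\log n})}$. This gives $n^{o(1)}$ update time in Theorem \ref{thm:announced}, $n^{1/2+o(1)}$ update time in Theorem \ref{thm:online}, and $n^{o(1)}$ query time in both.

\end{document}
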